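\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Cosmetic two-strand twists have bounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rogers proved that fibered knots in rational homology spheres have no cosmetic generalized crossing changes. We remove the fibering hypothesis for all orders greater than 36. In particular, the generalized cosmetic crossing conjecture holds in these orders for every knot in $S^3$. We also show that no knot in $S^3$ has a cosmetic two-strand twist, even or odd, of order greater than 73, which answers a question of Rogers in the negative.

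Both results come from a theorem on Dehn fillings of an arbitrary 3-manifold with torus boundary. Its main ingredient is a convexity argument in hyperbolic Dehn surgery space: two long slopes that differ by a power of a Dehn twist cannot give the same volume and the same Chern--Simons invariant.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in a closed, oriented 3-manifold $M$, and let $D$ be a disk which $K$ crosses twice, in opposite directions. A \emph{two-strand $n$-twist} along $D$ inserts $n\neq0$ signed half-twists into the two strands. Its \emph{order} is $|n|$, and $c=\partial D$ is its \emph{twisting circle}. When $n=2q$, the operation is a \emph{generalized crossing change of order $|q|$}. Following Rogers \cite{Rog}, we call a twist \emph{nugatory} if $c$ bounds a disk in $M-K$, and \emph{cosmetic} if it is not nugatory and yet produces a knot isotopic to $K$. Isotopies are not required to respect orientations of knots.

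\begin{conj}[Generalized cosmetic crossing conjecture]\label{ccc}
A generalized crossing change on a knot in $S^3$ is never cosmetic.
\end{conj}

The order one case is due to Lin \cite[Problem 1.58]{Kir}. The conjecture is known for the unknot \cite{ST}, for 2-bridge knots \cite{Tor}, and for fibered knots \cite{Kal}, and there are results for genus one knots and satellites \cite{BFKP,Ito,Balm}. The main theorem of \cite{Rog} extends the fibered case to rational homology spheres. Building on work of Lidman and Moore \cite{LM}, Lee \cite{Lee} recently proved the conjecture for knots whose branched double covers are L-spaces.

For arbitrary knots there is the asymptotic theorem of Kotelskiy, Lidman, Moore, Watson, and Zibrowius \cite{KLMWZ}. It says that along a fixed non-nugatory circle, the generalized crossing changes of sufficiently large order give pairwise distinct knots. The meaning of `sufficiently large' depends on the knot and on the circle, so this does not settle the conjecture in any given order. We settle it in all but finitely many orders.

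\begin{thm}\label{main1}
A null-homologous knot in a rational homology sphere admits no cosmetic generalized crossing change of order at least $37$.
\end{thm}

At the cost of doubling the constant, the ambient manifold can be arbitrary.

\begin{thm}\label{main2}
A rationally null-homologous knot in a closed, oriented 3-manifold admits no cosmetic generalized crossing change of order at least $74$.
\end{thm}

Example \ref{mazur} shows that the homological hypothesis cannot be dropped. We do not prove Conjecture \ref{ccc} in orders $1$ through $36$, and in that range our theorems do not replace those of \cite{Kal,Rog,Lee}. Theorem \ref{window} records what the method gives for small orders.

\subsection*{Twists of odd order}
Rogers found cosmetic two-strand twists of orders $1$ and $5$, and asked whether every odd order occurs for some knot in $S^3$ \cite[Question 4.8]{Rog}. Only finitely many do.

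\begin{thm}\label{main3}
A knot in a $\Z/2$-homology sphere admits no cosmetic two-strand twist of order at least $74$.
\end{thm}

All three theorems are deduced from the following one. We write $N(\alpha)$ for the Dehn filling of $N$ along $\alpha$, and $\cong$ for orientation-preserving homeomorphism.

\begin{thm}\label{fillthm}
Let $N$ be a compact, connected, oriented 3-manifold whose boundary is a torus. Let $\alpha$ and $h$ be distinct slopes on $\partial N$, and let $\alpha'$ be the image of $\alpha$ under the $n$th power of the Dehn twist along $h$. If $|n|\geq74$ and $N(\alpha)\cong N(\alpha')$, then $h$ bounds a disk in $N$.
\end{thm}

The central case is that of hyperbolic $N$. Bleiler, Hodgson, and Weeks \cite{BHW} distinguish long fillings by showing that the core becomes the shortest geodesic. Futer, Purcell, and Schleimer \cite{FPS1,FPS2} made this effective, with a threshold that depends on the systole of $N$, and they use hyperbolic invariants to test the remaining pairs of slopes.

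To obtain a threshold independent of $N$, we make no attempt to recognize the core. Two fillings of equal volume lie on one level curve of the volume function, in the uniform region of Dehn surgery space found by Hodgson and Kerckhoff \cite{HK}. This curve is convex. The formula of Neumann--Zagier and Yoshida \cite{NZ,Yos} expresses the difference of the Chern--Simons invariants as an integral along it, and convexity controls that integral. Short slopes are excluded by a scalar curvature argument adapted from Agol, Storm, Thurston, and Dunfield \cite{AST}.

\subsection*{Organization}
Section 2 states the results that we quote and derives some consequences of them. Section 3 contains the convexity argument, followed by the proofs of the theorems above. Section 4 discusses twists of small order, gives an example, and poses two questions.

\section{Preliminaries}

All 3-manifolds are compact and oriented, with boundary a possibly empty union of tori. Such a manifold is \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. We count $S^3$ and $S^1\times S^2$ as lens spaces. Geometrization and the uniqueness of the prime and JSJ decompositions are used freely.

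\subsection{Slopes related by Dehn twists}

Let $T$ be a torus, and let $\wedge$ be the intersection form on $V=H_1(T;\R)$. We represent slopes by primitive integral classes. Call $\alpha$ and $\alpha'$ \emph{twist-related} if
\begin{equation}\label{twist}
\alpha'=g(\alpha),\qquad g(v)=v+n(v\wedge h)h,
\end{equation}
for some integer $n\neq0$ and some slope $h$ with $p=\alpha\wedge h\neq0$. Their distance is then $\Delta=|\alpha\wedge\alpha'|=|n|p^2$.

\begin{lem}\label{arith}
In this situation let $f\neq\pm h$ be a slope, and put $a=|\alpha\wedge f|$ and $a'=|\alpha'\wedge f|$. Then $a+a'\geq|n|$. If $a=a'$, then $\alpha+\alpha'=jf$ for a divisor $j$ of $4$, and $\Delta=|j|a$.
\end{lem}

\begin{proof}
The difference $\alpha'\wedge f-\alpha\wedge f=np(h\wedge f)$ is a nonzero multiple of $n$, which proves the first claim. If $a=a'$, it also forces $\alpha'\wedge f=-\alpha\wedge f$. Hence $\alpha+\alpha'=jf$ for an integer $j$, and $\Delta=|j|a$. Since $g+g^{-1}=2$, we have $4\alpha=(1+g^{-1})(1+g)\alpha=j(1+g^{-1})f$. As $\alpha$ is primitive, $j$ divides $4$.
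\end{proof}

If $T$ is a boundary component of a hyperbolic manifold, a cusp cross-section scaled to have area one gives $V$ a Euclidean norm $|\cdot|$, the \emph{normalized length}. It satisfies $|v\wedge v'|\leq|v||v'|$.

\subsection{Volume under Dehn filling}\label{volsec}

The \emph{pieces} of a 3-manifold $Q$ are the JSJ pieces of its prime summands. Let $\vol Q$ be the total volume of the hyperbolic pieces. Let $\xi(Q)$ be the sum of $\max\{0,-\chi(O)\}$ over the base orbifolds $O$ of the Seifert fibered pieces. Both invariants are additive under connected sum, and under gluing irreducible manifolds along incompressible tori. Since $\vol$ is proportional to simplicial volume, it is subadditive under any gluing along tori \cite{Soma,Thu}.

Suppose that $Q$ is hyperbolic. Choose bases $\mu_j,\lambda_j$ on some of its boundary tori, and fill these along $\mu_j+m\lambda_j$. For large $m$ the result is hyperbolic, and its volume and remaining cusp shapes converge to those of $Q$ \cite{Thu,NZ}. If every torus is filled, the Chern--Simons invariants also converge, to an invariant $\CS Q$ of the oriented manifold $Q$ that does not depend on the bases \cite{Mhf,Yos}. Here $\CS$ takes values in $\R/\pi^2\Z$, normalized so that $\vol+i\CS$ is the complex volume.

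Given a hyperbolic manifold $P$ with a distinguished boundary torus $T$, we write $P_m$ for the one-cusped manifold obtained by filling all the \emph{other} tori in this way. If there are none, $P_m=P$.

We need the following consequence of Perelman's work.

\begin{thm}[{\cite[Sections 3 and 4]{AST}}]\label{astthm}
Let a closed 3-manifold $Y$ be the union of two Riemannian manifolds of scalar curvature at least $-6$, glued by an isometry of their boundaries. If the two outward mean curvatures have nonnegative sum everywhere, then the total Riemannian volume is at least $\vol Y$.
\end{thm}

In \cite{AST} this is applied after replacing a tube by a cusp. The next lemma makes the opposite replacement. See Viaggi \cite{Via} for other estimates on drilling and filling obtained from scalar curvature.

\begin{lem}\label{short}
Let $P$ be hyperbolic and let $\alpha$ be a slope on a boundary torus $T$. Then $\vol P(\alpha)<\vol P$. If $|\alpha|\leq7.6$, then $\vol P-\vol P(\alpha)>0.148$.
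\end{lem}

\begin{proof}
Put $A=3.3$. We show that
\begin{equation}\label{drop}
\vol P-\vol P(\alpha)\geq\frac A2\left(1-\sqrt{\frac{A|\alpha|^2}{A|\alpha|^2+4\pi^2}}\right).
\end{equation}
This suffices, since the right side is positive, decreases with $|\alpha|$, and equals $0.1482\ldots$ when $|\alpha|=7.6$.

First let $P$ have one cusp. Its maximal cusp torus has area at least $3.35$ \cite{CM}, so we can remove an embedded cusp with boundary area $A$ and volume $A/2$. Define $R$ by $2\pi\sinh R=\sqrt A\,|\alpha|$. For a suitable complex length of the core, the boundary of a hyperbolic tube of radius $R$ is isometric to the cusp torus, with the meridian corresponding to $\alpha$. This tube has volume $(A/2)\tanh R$. When it is glued in, the outward mean curvatures sum to $\coth R+\tanh R-2>0$. Theorem \ref{astthm} now gives \eqref{drop}.

In general, form $P_m$ using classes $\lambda_j$ which are not fiber slopes of Seifert pieces of $P(\alpha)$. For large $m$, filling $P(\alpha)$ along the slopes $\mu_j+m\lambda_j$ keeps its JSJ tori incompressible and its hyperbolic pieces hyperbolic. Thus $\vol P_m(\alpha)\to\vol P(\alpha)$, and \eqref{drop} for $P$ is the limit of \eqref{drop} for $P_m$.
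\end{proof}

Recall what happens when a Seifert manifold is filled along a slope at distance $a$ from the fiber. If $a\geq1$, the fibration extends with a new fiber of order $a$, and the Euler characteristic of the base orbifold increases by $1/a$. If $a=0$, the result is a connected sum of lens spaces and solid tori \cite{Heil}. Also, the solid torus is the only Seifert manifold with compressible boundary.

\begin{lem}\label{mono}
Let $Q$ be irreducible with incompressible boundary, and let $Q'$ be obtained by filling some of its boundary tori. Then either $\vol Q'<\vol Q$, or $\vol Q'=\vol Q$ and $\xi(Q')\leq\xi(Q)$.
\end{lem}

\begin{proof}
We induct on the number of pieces of $Q$, and then on the number of filled tori. Let $s$ be one of the filling slopes, lying on the piece $S$. If $S$ is hyperbolic, Lemma \ref{short} and subadditivity give $\vol Q'<\vol Q$.

Let $S$ be Seifert fibered. If $S(s)$ is closed, the claim follows from the facts just recalled. If $S(s)$ is Seifert fibered with incompressible boundary, then $Q(s)$ has the same volume as $Q$, smaller $\xi$, and no more pieces, so induction applies to $Q(s)$. Otherwise $S(s)$ is a connected sum of lens spaces and solid tori. Then $Q'$ is a connected sum of lens spaces, solid tori, and fillings of the components of $\overline{Q-S}$. These components have fewer pieces than $Q$, so induction applies to them.
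\end{proof}

\subsection{Hyperbolic Dehn surgery space}\label{hdssec}

Let $P$ be hyperbolic with exactly one boundary torus, let $V=H_1(\partial P;\R)$, and put
\[
\Omega=\{x\in V:|x|>7.5832\}\cup\{\infty\}.
\]
Hodgson and Kerckhoff deform the complete structure, which sits at $\infty$, along rays of $V$. This gives an incomplete hyperbolic structure with Dehn surgery coefficient $x$ for every finite $x\in\Omega$. Let $\cL_x:V\to\C$ be its complex length function, which is real linear. Let $\cA(x)=|\det\cL_x|$ be its visual area, and let $\delta(x)$ be $\vol P$ minus its volume. When $\alpha\in\Omega$ is a slope, the completion is the hyperbolic manifold $P(\alpha)$.

To state their estimates, put $\kappa=3.3957$ and
\begin{align*}
F_+(z)&=\frac\kappa2(1-z^2)\exp\Big(\frac{z^2-1}{z^2+1}\Big),\\
F_-(z)&=\kappa\,\frac{1-z^2}{1+z^2}\exp\Big(-\int_{z^2}^1\frac{(1-u)\,du}{6u-u^2-1}\Big),\\
G_+(z)&=\frac{\kappa z^2(z^4+4z^2-1)}{2(1+z^2)^3},\qquad
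G_-(z)=\frac{\kappa z^2(3-z^2)(z^4+4z^2-1)}{2(1+z^2)^2(6z^2-z^4-1)}.
\end{align*}

\begin{thm}[Hodgson--Kerckhoff \cite{HK}]\label{hkthm}
These structures have the following properties.
\begin{enumerate}
\item[(a)] The disk $\Omega$ has a complex structure, compatible with the smooth structure of $V$, for which $x\mapsto\cL_x$ is holomorphic. We have $\cL_\infty=0$ and $\cL_{-x}=-\cL_x$. For finite $x$, the map $\cL_x$ is a real isomorphism and $\cL_x(x)=2\pi i$.
\item[(b)] The function $r\mapsto r\cA(rx)$ is non-increasing, and $\delta(x)=\int_1^\infty\cA(rx)\frac{dr}{2r}$.
\item[(c)] If $z_\pm\in[1/\sqrt3,1]$ are defined by $F_\pm(z_\pm)=4\pi^2/|x|^2$, then
\[
\int_{z_-}^1G_-(z)\,dz\leq\delta(x)\leq\int_{z_+}^1G_+(z)\,dz.
\]
\end{enumerate}
\end{thm}

Part (a) combines the radial deformations that prove \cite[Theorem 1.1]{HK} with the local parametrization of \cite[Theorem 1.4]{HK} and, at $\infty$, that of Thurston. The complex structure is the one on the space of holonomy representations. Part (c) is \cite[Theorem 5.12]{HK}, with the functions written out.

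The formula in (b) is Schl\"afli's. The monotonicity comes from the differential inequality of \cite[Section 5]{HK} which underlies the lower bound in (c). Along a ray, with $s=1/r$ and $v=\cA/s^2$, it reads
\[
\frac sv\frac{dv}{ds}\geq-\frac1{\sinh^2R}\cdot\frac{2\sinh^2R+1}{2\sinh^2R+3},
\]
where $R$ is the tube radius. Throughout $\Omega$ one has $\tanh R\geq1/\sqrt3$, so the right side is at least $-1$. Thus $sv=\cA/s$ is non-decreasing in $s$.

\begin{cor}\label{numbers}
If $|x|^2\geq73.8$, then $\delta(x)\leq0.1478$. If $|x|=7.6$, then $\delta(x)>0.148$.
\end{cor}

\begin{proof}
The function $F_+$ is decreasing, and $F_+(0.77)=0.5353\ldots>4\pi^2/73.8$. So in the first case $z_+>0.77$, and
\[
\delta(x)\leq\frac\kappa2\left[z-\frac{\arctan z}2-\frac{3z}{2(1+z^2)}+\frac z{(1+z^2)^2}\right]_{0.77}^1=0.14773\ldots.
\]
In the second case, the bound $F_-(z)\leq\kappa(1-z^2)/(1+z^2)$ gives $z_-<0.816$. On $[0.816,1]$ the function $G_-$ is increasing, with $G_-(0.816)>0.78$ and $G_-(0.9)>0.83$. Hence $\delta(x)>0.084\cdot0.78+0.1\cdot0.83>0.148$.
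\end{proof}

Extend $\wedge$ complex bilinearly to $V\otimes\C$, and define $w(x)\in V\otimes\C$ by $\cL_x(v)=v\wedge w(x)$. Since $x\wedge w=2\pi i$, we can write
\begin{equation}\label{wdef}
w=\ell x+it,\qquad\ell=\ell(x)\in\R,\quad t=t(x)\in V,\quad x\wedge t=2\pi.
\end{equation}
Then $\det\cL_x=2\pi\ell$, so $\ell$ never vanishes. We choose the sign of $\wedge$ so that $\ell>0$. This choice depends only on the orientation of $P$, and it gives $\cA=2\pi\ell$. Because $\Omega$ is simply connected,
\[
\Phi(x)=\frac14\int_\infty^xw\wedge dw
\]
is a well-defined holomorphic function. The functions $\ell$, $\delta$, and $\Phi$ are even, and $t$ is odd.

\begin{thm}[Neumann--Zagier \cite{NZ}, Yoshida \cite{Yos}]\label{nzy}
If $\alpha\in\Omega$ is a slope and $\beta$ is an integral class with $\beta\wedge\alpha=1$, then, modulo $i\pi^2\Z$,
\[
\vol P(\alpha)+i\CS P(\alpha)\equiv\vol P+i\CS P-\frac\pi2\cL_\alpha(\beta)+i\Phi(\alpha).
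\]
\end{thm}

Here $\cL_\alpha(\beta)$ is the complex length of the core, and $-\Phi$ is the function $\frac14\int(v\,du-u\,dv)$ of \cite{NZ}. The formula is often stated near the complete structure. It holds on all of $\Omega$ because the underlying variation formula for the Chern--Simons invariant is valid along any path of representations \cite{KK}. The overall sign convention for $\CS$ will not matter.

\subsection{Regluing along a torus}

Let $\rho(Y)\in\R$ be the Cheeger--Gromov invariant of the universal cover of a closed, oriented 3-manifold $Y$. It is an invariant of the oriented manifold. If $W$ is a compact, oriented 4-manifold whose boundary components $Y_i$ are $\pi_1$-injective, then
\begin{equation}\label{rho}
\sum_i\rho(Y_i)=\sign^{(2)}W-\sign W,
\end{equation}
where $\sign^{(2)}$ is the $L^2$-signature of the universal cover \cite{CW}.

\begin{lem}\label{reglue}
Let $Y'$ be obtained from a closed 3-manifold $Y$ by cutting along a torus $T$ and regluing by the $n$th power of a Dehn twist. If $T$ is incompressible in both manifolds and $|n|\geq10$, then $Y\not\cong Y'$.
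\end{lem}

\begin{proof}
For $g\in SL_2(\Z)$ let $T_g$ be the torus bundle with monodromy $g$. A torus bundle over a pair of pants is $L^2$-acyclic. By \eqref{rho}, the coboundary of $g\mapsto\rho(T_g)$ is therefore the signature cocycle, up to sign. Since $SL_2(\Z)$ has finite abelianization, this function is Meyer's function \cite{Mey}, up to sign. Its value on the $n$th power $g$ of a Dehn twist is $\pm(|n|/3-1)$.

Form $W$ from $Y\times[0,1]$ and $T_g\times[0,1]$ by identifying a collar of $T$ in $Y\times\{1\}$ with a collar of a fiber in $T_g\times\{1\}$. For a suitable identification, the boundary components are $Y$, $T_g$, and $Y'$, with $Y$ and $Y'$ oppositely oriented. We have $\pi_1W=\pi_1Y*_{\Z^2}\pi_1T_g$. The manifold $W$ arises from $Y'$ by the same construction, so all three boundary components are $\pi_1$-injective.

By the Mayer--Vietoris sequence, the classes carried by $Y\sqcup T_g$ have codimension at most $2$ in $H_2(W;\R)$. Thus $|\sign W|\leq2$. As $T$ is $L^2$-acyclic, the same sequence gives $\sign^{(2)}W=0$. Hence $|\rho(Y)-\rho(Y')|\geq|n|/3-3>0$.
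\end{proof}

\subsection{Two-strand twists and branched double covers}\label{covsec}

Let $B$ be the ball in which a two-strand twist takes place, with $c\subset\partial B$, and let $K_n$ be the result of the $n$-twist on $K=K_0$. We consider two settings:
\begin{enumerate}
\item[(i)] $M$ is a $\Z/2$-homology sphere;
\item[(ii)] $M$ is a rational homology sphere, $K$ is null-homologous, and $n$ is even.
\end{enumerate}
In (i), let $\Sigma(K_n)$ be the unique double cover of $M$ branched along $K_n$. In (ii), let it be the one defined by linking number with $K_n$ modulo $2$. In both settings $\Sigma(K_n)$ is an invariant of the unoriented knot, and its restriction $N$ over $\overline{M-B}$ does not depend on $n$. In (ii) this holds because the cycle $K_n-K$ lies in $B$.

The boundary of $N$ is a torus. Let $\lambda$ be the slope of a lift of $c$. A half-twist about $c$ lifts to a Dehn twist along $\lambda$, so the Montesinos trick gives
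\begin{equation}\label{mont}
\Sigma(K_n)\cong N(\mu+n\lambda)
\end{equation}
for a basis $\mu,\lambda$ of $H_1(\partial N)$; see \cite[Section 2.4]{Rog}. The argument for the next lemma is that of \cite{Tor,LM,Rog}.

\begin{lem}\label{descend}
If $\lambda$ bounds a disk in $N$, then $c$ bounds a disk in $\overline{M-B}$ disjoint from $K$.
\end{lem}

\begin{proof}
Let $\iota$ be the covering involution. The equivariant loop theorem \cite{MY} gives a compressing disk for $\partial N$ which is either $\iota$-invariant or disjoint from its image. Its slope is $\lambda$, since at most one slope is null-homologous in $N$. The map $\iota$ preserves orientation and acts by $-1$ on $H_1(\partial N)$, so it exchanges the two sides of an invariant disk. After a push-off, we may therefore assume that the disk is disjoint from its image.

It then projects to an embedded disk that misses $K$. The boundary of this disk is a curve in the four-punctured sphere $\partial B-K$ whose lifts have slope $\lambda$. Such a curve is isotopic to $c$.
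\end{proof}

\section{Proof of Theorems \ref{main1}--\ref{fillthm}}

\subsection{Level curves of the volume}

In this subsection $P$ has one cusp, and the notation is that of Section \ref{hdssec}. We use two vector fields on $\Omega-\{\infty\}$. A prime denotes differentiation along the inward radial field $x\mapsto-x$, and a dot denotes differentiation along the field $x\mapsto t(x)$.

\begin{lem}\label{calc}
There is a complex-valued function $\sigma$, with $k:=\ell\re\sigma\geq0$, such that
\begin{align}
t'&=t+(\im\sigma)x,&4\re\Phi'&=2\pi\im\sigma,&\delta'&=\pi\ell\geq\delta,\label{radial}\\
\dot t&=-kx,&4\re\dot\Phi&=2\pi(\ell^2-k),&\dot\delta&=0.\label{angular}
\end{align}
\end{lem}

\begin{proof}
Differentiating $x\wedge w=2\pi i$ and using \eqref{wdef} gives
\[
x\wedge w'=2\pi i,\qquad x\wedge\dot w=2\pi\ell.
\]
The first equation says that $w'=it+\sigma x$ for some $\sigma\in\C$. Since $w$ is holomorphic on a Riemann surface, $\dot w$ is a complex multiple of $w'$. The second equation then gives $\dot w=-i\ell w'$. Taking real and imaginary parts, we find
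\[
\ell'=\ell+\re\sigma,\qquad t'=t+(\im\sigma)x,\qquad\dot\ell=\ell\im\sigma,\qquad\dot t=-kx.
\]
Also $4\Phi'=w\wedge w'=2\pi i(\ell-\sigma)$, and hence $4\dot\Phi=2\pi\ell(\ell-\sigma)$.

The monotonicity in Theorem \ref{hkthm}(b) says that $\ell'\geq\ell$, so $k\geq0$. The integral formula there gives $\delta'=\cA/2=\pi\ell$, and together with $\cA(rx)\leq\cA(x)/r$ for $r\geq1$ it gives $\delta\leq\pi\ell$. Finally, $\frac\pi2\ell+\im\Phi$ also has radial derivative $\pi\ell$ and vanishes at $\infty$, so it equals $\delta$. Therefore $\dot\delta=\frac\pi2\ell\im\sigma-\frac\pi2\ell\im\sigma=0$.
\end{proof}

\begin{lem}\label{convex}
For $0<d<0.148$, the level set $\Gamma_d=\{\delta=d\}$ is a closed orbit of the field $t$. It bounds a convex region that is symmetric about the origin and contains the disk of radius $7.6$. On $\Gamma_d$ we have $|t|\leq2\pi/7.6$.
\end{lem}

\begin{proof}
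Along each ray, $\delta$ decreases to $0$ with nonzero derivative, and it exceeds $d$ at radius $7.6$ by Corollary \ref{numbers}. So $\Gamma_d$ is a smooth closed curve meeting each ray once, beyond that radius. It is symmetric because $\delta$ is even.

By \eqref{angular} it is an orbit of $t$, and it runs counterclockwise because $x\wedge\dot x=2\pi$. It is convex because $\dot x\wedge\ddot x=t\wedge\dot t=2\pi k\geq0$. The tangent line at $x$ is $\{v:v\wedge t(x)=2\pi\}$. Its distance from the origin is $2\pi/|t(x)|$, which must be at least $7.6$.
\end{proof}

For finite $x_0,x_1\in\Omega$ with $x_0\wedge x_1>0$, put
\[
e=e(x_0,x_1)=\frac{2\pi(x_1-x_0)}{x_0\wedge x_1}.
\]
The line through $x_0$ and $x_1$ is $\{v:v\wedge e=2\pi\}$. Define the real number
\[
E(x_0,x_1)=\re\Phi(x_1)-\re\Phi(x_0)-\tfrac14\big(t(x_1)-t(x_0)\big)\wedge e.
\]
The next lemma is the only step of the hyperbolic argument that uses the relation \eqref{twist}.

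\begin{lem}\label{csdiff}
If $\alpha_0,\alpha_1\in\Omega$ are twist-related slopes with $\alpha_0\wedge\alpha_1>0$, then
\[
\CS P(\alpha_1)-\CS P(\alpha_0)\equiv E(\alpha_0,\alpha_1)\pmod{\pi^2}.
\]
\end{lem}

\begin{proof}
Write $\alpha_1=g(\alpha_0)$ as in \eqref{twist}. Choose an integral class $\beta_0$ with $\beta_0\wedge\alpha_0=1$, and put $\beta_1=g(\beta_0)$. Both $e$ and $\beta_1-\beta_0$ are multiples of $h$, so $\beta_0\wedge e=\beta_1\wedge e$.

For $j=0,1$ we have $\alpha_j\wedge(t(\alpha_j)-e)=0$, so $t(\alpha_j)=e+b_j\alpha_j$ for some $b_j\in\R$. Then $t(\alpha_j)\wedge e=2\pi b_j$ and $\im\cL_{\alpha_j}(\beta_j)=\beta_j\wedge t(\alpha_j)=\beta_j\wedge e+b_j$. Theorem \ref{nzy} becomes
\[
\CS P(\alpha_j)\equiv\CS P+\re\Phi(\alpha_j)-\tfrac14t(\alpha_j)\wedge e-\tfrac\pi2\beta_j\wedge e,
\]
and subtracting the two equations proves the lemma.
\end{proof}

\begin{propn}\label{area}
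Let $0<d<0.148$, and let $x_0,x_1\in\Gamma_d$ satisfy $\Delta:=x_0\wedge x_1>0$. Then $E=E(x_0,x_1)$ satisfies
\[
\frac{d^2\Delta}{4\pi^2}\ \leq\ \min\Big\{E,\ \frac{4\pi^2}\Delta-E\Big\}\ \leq\ \frac{\pi^2}9.
\]
\end{propn}

\begin{proof}
Write $t_j=t(x_j)$. The pair $(x_1,-x_0)$ also lies on $\Gamma_d$, and $x_1\wedge(-x_0)=\Delta$. Since $\Phi$ is even and $t$ is odd,
\begin{align*}
E(x_0,x_1)+E(x_1,-x_0)
&=-\frac\pi{2\Delta}\big[(t_1-t_0)\wedge(x_1-x_0)+(t_1+t_0)\wedge(x_1+x_0)\big]\\
&=\frac\pi\Delta\,(x_0\wedge t_0+x_1\wedge t_1)=\frac{4\pi^2}\Delta.
\end{align*}
So we must prove the lower bound for both of these pairs, and the upper bound for one of them.

Parametrize the arc of $\Gamma_d$ from $x_0$ to $x_1$ by the flow time $\tau$ of the field $t$. By \eqref{angular},
\[
4E(x_0,x_1)=\int\big(2\pi\ell^2+k\,(x\wedge e-2\pi)\big)\,d\tau.
\]
By convexity, the arc lies on the far side of its chord from the origin. Thus $x\wedge e\geq2\pi$ along it, and the second term of the integrand is nonnegative. Moreover $\int2\pi\,d\tau=\int x\wedge\dot x\,d\tau$ is twice the area of the sector spanned by the arc, so it is at least $\Delta$. Since $\ell\geq d/\pi$ by \eqref{radial}, we obtain $4E(x_0,x_1)\geq d^2\Delta/\pi^2$. The same argument applies to $(x_1,-x_0)$.

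One of the two pairs subtends an angle of at most $\pi/2$, and we may take it to be $(x_0,x_1)$. Put $C=7.6$. Every point of the segment from $x_0$ to $x_1$ has norm at least $C/\sqrt2$. The rest of the line through them misses the interior of the convex region, so its points have norm at least $C$. Hence $|e|\leq2\sqrt2\,\pi/C$, and Lemma \ref{convex} gives
\[
\tfrac14|(t_1-t_0)\wedge e|\leq2\sqrt2\,\pi^2/C^2.
\]
Next, let $\gamma$ be the half of $\Gamma_d$ running from $x_0$ to $-x_0$. Since $\Phi$ is even, \eqref{angular} gives $\int_\gamma\ell^2\,d\tau=\int_\gamma k\,d\tau$. Along $\gamma$ the vector $t$ turns monotonically through the angle $\pi$. Therefore
\[
\re\Phi(x_1)-\re\Phi(x_0)\leq\frac14\int_\gamma2\pi\ell^2\,d\tau=\frac14\int_\gamma t\wedge\dot t\,d\tau\leq\frac\pi4\Big(\frac{2\pi}C\Big)^2.
\]
Adding the two estimates, $E(x_0,x_1)\leq(2\sqrt2+\pi)\pi^2/C^2<\pi^2/9$.
\end{proof}

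\subsection{Filling a hyperbolic piece}

We can now prove the central result. It puts no condition on the power $n$ in \eqref{twist}.

\begin{thm}\label{core}
Let $N$ be irreducible, with boundary an incompressible torus, and suppose that the piece $P$ containing $\partial N$ is hyperbolic. If $\alpha$ and $\alpha'$ are twist-related slopes with $N(\alpha)\cong N(\alpha')$, then both have normalized length less than $\sqrt{74}$ in $P$.
\end{thm}

\begin{proof}
Suppose not, say $|\alpha'|^2\geq74$. Form the one-cusped manifolds $P_m$ of Section \ref{volsec}, with $T=\partial N$, and give a subscript $m$ to the objects associated with $P_m$.

A maximal cusp torus has area at least $\sqrt3/2$, so a slope of normalized length greater than $7.6$ has length greater than $2\pi$ on it. By the $2\pi$-theorem \cite{BH} and geometrization, filling $P$ along such a slope gives a hyperbolic manifold. In particular $P(\alpha')$ is hyperbolic. By Lemma \ref{short} and Corollary \ref{numbers},
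\[
d:=\vol P-\vol P(\alpha')=\lim_{m\to\infty}\delta_m(\alpha')\in(0,0.1478].
\]
By subadditivity,
\[
\vol N-d=\vol N(\alpha')=\vol N(\alpha)\leq\vol N-\big(\vol P-\vol P(\alpha)\big).
\]
Lemma \ref{short} now shows that $|\alpha|>7.6$, so $P(\alpha)$ is hyperbolic as well.

The pieces of $N(\alpha)$ are thus $P(\alpha)$ and the pieces of $N$ other than $P$, and likewise for $\alpha'$. Cancelling the common pieces gives $P(\alpha)\cong P(\alpha')$. From here on the roles of the two slopes are symmetric, and we order them so that $\Delta=\alpha\wedge\alpha'>0$. By Section \ref{volsec} and Lemma \ref{csdiff},
\begin{equation}\label{limits}
\delta_m(\alpha)\to d,\qquad\delta_m(\alpha')\to d,\qquad E_m(\alpha,\alpha')\to0\ \text{ in }\R/\pi^2\Z.
\end{equation}

The two slopes need not lie on exactly the same level curve of $\delta_m$. For large $m$, let $r_m\alpha'$ be the point where the ray through $\alpha'$ meets the level curve through $\alpha$. By \eqref{radial}, the function $r\mapsto r\delta_m(r\alpha')$ is non-increasing. Hence $r_m$ lies between $1$ and $\delta_m(\alpha')/\delta_m(\alpha)$, and so $r_m\to1$.

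Differentiate $E_m(\alpha,x)$ radially in $x$, using \eqref{radial}. Since $x\wedge e=2\pi$, the terms containing $\sigma$ cancel, leaving
\[
4E_m'=-t_m(x)\wedge e-\big(t_m(x)-t_m(\alpha)\big)\wedge e'.
\]
Here $e=e(\alpha,x)$ does not depend on $m$. On the segment from $\alpha'$ to $r_m\alpha'$ we have $\delta_m<0.148$, so Lemma \ref{convex} bounds the right side independently of $m$. It follows that $E_m(\alpha,r_m\alpha')-E_m(\alpha,\alpha')\to0$.

By Proposition \ref{area}, a subsequence of $E_m(\alpha,r_m\alpha')$ converges to a number $E$ with
\[
0<\min\Big\{E,\ \frac{4\pi^2}\Delta-E\Big\}\leq\frac{\pi^2}9.
\]
By \eqref{limits}, $E\in\pi^2\Z$. Thus $\pi^2\leq E<4\pi^2/\Delta$, which forces $\Delta\leq3$. But then $4\pi^2/\Delta-E$ is a positive integer multiple of $\pi^2/\Delta$, so both terms in the minimum are at least $\pi^2/3$. This is a contradiction.
\end{proof}

\subsection{Completing the proofs}

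\begin{proof}[Proof of Theorem \ref{fillthm}]
We use the notation of \eqref{twist}, so that $\Delta=|n|p^2\geq74$. Closed prime summands of $N$ can be cancelled from $N(\alpha)\cong N(\alpha')$, so we may assume that $N$ is irreducible. We suppose that $h$ bounds no disk and derive a contradiction.

First let $N$ be a solid torus, with meridian $f\neq\pm h$. Comparing first homology gives $a=a'$ in Lemma \ref{arith}, so $a\geq37$. For a suitable longitude $l$ and integer $b$,
\begin{equation}\label{bj}
\alpha=al+bf,\qquad-\alpha'=al+(b-j)f.
\end{equation}
By the oriented classification of lens spaces, either $b\equiv b-j$ or $b(b-j)\equiv1$ modulo $a$. The first is impossible, as $0<|j|\leq4$. The second gives $(2b-j)^2\equiv4+j^2\pmod{4a}$. Now $\alpha-\alpha'=2al+(2b-j)f$ is divisible by $np$, so $\Delta$ divides $(2b-j)^2$. Also $\Delta=|j|a$ divides $4a$. Hence $\Delta$ divides $4+j^2\leq20$, a contradiction.

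So $\partial N$ is incompressible. Let $P$ be the piece containing it. If $P$ is hyperbolic, then $|\alpha||\alpha'|\geq\Delta\geq74$, contrary to Theorem \ref{core}.

Thus $P$ is Seifert fibered, and it is neither a solid torus nor $T^2\times I$. If it is the twisted $I$-bundle over the Klein bottle, we use its fibration over the disk with two cone points. Let $O$ be the base orbifold, let $f$ be the fiber slope on $\partial N$, and put $a=|\alpha\wedge f|$ and $a'=|\alpha'\wedge f|$. We may assume that $a\leq a'$. Call the situation \emph{cabled} if $f=\pm h$, $|p|=1$, and $P$ has a singular fiber. In Cases 1--4 we assume that it is not cabled.

\smallskip\noindent\emph{Case 1: $P=N$.}
If $a'\geq2$, the base of $N(\alpha')$ has at least three cone points when it is a sphere, and at least two when it is a projective plane. If $a'\leq1$, then Lemma \ref{arith} gives $f=\pm h$ and $|p|=1$. In that event $P$ has no singular fibers, and the base of $N(\alpha')$ is neither a sphere nor a projective plane. Either way, $N(\alpha')$ is irreducible and is not a lens space. So $N(\alpha)$ is not a connected sum of lens spaces, and $a\geq1$.

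The two fillings are now Seifert fibered over the same underlying surface. By the classification of Seifert fibrations \cite{JN}, two such fibrations of an oriented manifold other than a lens space have the same Euler number. But the Euler number of the filling along $al+bf$, where $l$ is a fixed class dual to $f$, is a constant plus or minus $b/a$. It therefore determines the slope, a contradiction.

\smallskip
In Cases 2--4 we have $P\neq N$. Then $O$ has at least two boundary circles, and $-\chi(O)\geq1/2$.

\smallskip\noindent\emph{Case 2: $P\neq N$ and $f=\pm h$.}
Since the situation is not cabled, $P(\alpha)$ and $P(\alpha')$ are not solid tori, so they have incompressible boundary. Choose a vertical annulus in $P$ from $\partial N$ to another boundary torus $T'$. Twisting $\pm n$ times along it takes $\alpha$ to $\alpha'$. Thus $N(\alpha')$ is obtained from $N(\alpha)$ by cutting along $T'$ and regluing by $\pm n$ Dehn twists along the fiber. The torus $T'$ is incompressible in both manifolds, so this contradicts Lemma \ref{reglue}.

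\smallskip\noindent\emph{Case 3: $P\neq N$, $f\neq\pm h$, and $a=a'$.}
Here $a\geq37$ by Lemma \ref{arith}. So $P(\alpha)$ and $P(\alpha')$ have incompressible boundary and unique fibrations, and they are pieces of the respective fillings. Equation \eqref{bj} holds for a class $l$ dual to $f$. The oriented Seifert invariants of the two new fibers are then $b/a$ and $(b-j)/a$, up to a common sign, and these differ in $\Q/\Z$. All other singular fibers are common to the two fillings. Hence the multisets of invariants of singular fibers of order $a$ in the pieces of $N(\alpha)$ and $N(\alpha')$ are different, a contradiction.

\smallskip\noindent\emph{Case 4: $P\neq N$, $f\neq\pm h$, and $a<a'$.}
Here $a'>37$, so $P(\alpha')$ has incompressible boundary, and
\[
\vol N(\alpha')=\vol N,\qquad\xi(N(\alpha'))=\xi(N)-1/a'.
\]
If $a\geq1$ and $P(\alpha)$ has incompressible boundary, then $\xi(N(\alpha))=\xi(N)-1/a$, a contradiction. Otherwise $P(\alpha)$ is a connected sum of lens spaces and solid tori. Then $N(\alpha)$ is a connected sum of lens spaces and fillings of the components of $\overline{N-P}$. By Lemma \ref{mono}, either $\vol N(\alpha)<\vol N$ or $\xi(N(\alpha))\leq\xi(N)-1/2$. Both are impossible.

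\smallskip\noindent\emph{Case 5: the cabled situation.}
The arguments so far prove the theorem, for every $N$, whenever $|p|\geq2$. Choose an annulus in $O$ that has the image of $\partial N$ as one boundary circle and contains exactly one cone point, of order $r\geq2$. Its preimage is a cable space $S$. Put $N_1=\overline{N-S}$.

Both $S(\alpha)$ and $S(\alpha')$ are solid tori. Their meridians $\alpha_1,\alpha_1'\subset\partial N_1$ have distance $r$ from the fiber. Twisting along a vertical annulus joining the two boundary tori of $S$ shows that $\alpha_1'$ is the image of $\alpha_1$ under $\pm n$ Dehn twists along the fiber. Since $N_1(\alpha_1)\cong N_1(\alpha_1')$, the case $|p|\geq2$ shows that the fiber bounds a disk in $N_1$. This contradicts the incompressibility of $\partial N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main3}]
A generalized crossing change of order at least $37$ is a two-strand twist of even order at least $74$. So in both theorems we are in one of the settings of Section \ref{covsec}, with $|n|\geq74$. If $K_n$ is isotopic to $K$, then $N(\mu)\cong N(\mu+n\lambda)$ by \eqref{mont}. Theorem \ref{fillthm} shows that $\lambda$ bounds a disk in $N$, and Lemma \ref{descend} shows that the twist is nugatory.
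\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $X$ be the exterior of $K\cup c$. Let $\mu$ be the meridian of $c$, and let $\lambda$ be the longitude given by $D$. The exteriors of $K$ and of the new knot $K'$ are $X(\mu)$ and $X(\mu+q\lambda)$, where $|q|\geq74$. An isotopy from $K$ to $K'$ gives an orientation-preserving homeomorphism $\varphi$ between them which preserves the meridian slope on the remaining boundary torus $T_K$.

The curve $c$ is null-homologous in the exterior of $K$, so a rational Seifert surface for $K$ can be made disjoint from $c$ by adding tubes. The two exteriors therefore have the same rational longitude on $T_K$, and this slope is not the meridian. Preserving two slopes and the orientation, $\varphi$ acts on $H_1(T_K)$ by $\pm1$.

Form $N$ by gluing a trefoil exterior to $X$ along $T_K$. Since the trefoil is invertible, $\varphi$ extends, and $N(\mu)\cong N(\mu+q\lambda)$. By Theorem \ref{fillthm}, $\lambda$ is null-homotopic in $N$.

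If $T_K$ is incompressible in $X$, then $\pi_1X$ injects into $\pi_1N$. Otherwise $X$ is the connected sum of a solid torus bounded by $T_K$ and a manifold $X_1$ containing $\lambda$, and $\pi_1X_1$ is a free factor of $\pi_1N$. In either case $\lambda$ is null-homotopic in $X$. By Dehn's lemma, $c$ bounds a disk in $M-K$.
\end{proof}

\section{Twists of small order and limits of the results}

\subsection{Twists of arbitrary order}

Since Theorem \ref{core} holds for every $n\neq0$, it also applies to ordinary crossing changes and to band surgeries.

\begin{thm}\label{window}
Let $K_n$, $n\in\Z$, be the knots obtained by two-strand twists along a fixed disk from a knot in a $\Z/2$-homology sphere. Suppose that the manifold $N$ of Section \ref{covsec} is hyperbolic. Then there is a set $J$ of at most $74$ consecutive integers such that $K_m$ and $K_n$, for $m\neq n$, can be isotopic only if both $m$ and $n$ lie in $J$. If $|\lambda|\leq1/\sqrt{74}$, then the knots $K_n$ are pairwise distinct.
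\end{thm}

\begin{proof}
Let $J=\{n\in\Z:|\mu+n\lambda|<\sqrt{74}\}$. By \eqref{mont} and Theorem \ref{core}, isotopic pairs have both indices in $J$. This set consists of consecutive integers because the norm is convex. For $m,n\in J$ we have $|m-n|\leq|\mu+m\lambda||\mu+n\lambda|<74$. Finally, $1\leq|\mu+n\lambda||\lambda|$ for every $n$, so $J$ is empty when $|\lambda|\leq1/\sqrt{74}$.
\end{proof}

\subsection{Examples}

Rogers' cosmetic twist of order $5$ on the figure-eight knot \cite[Section 4.1]{Rog} shows that the constant in Theorems \ref{main3} and \ref{fillthm} cannot be lowered below $6$. The next example shows that no constant works in Theorem \ref{main2} without a homological hypothesis.

\begin{ex}\label{mazur}
Let $K\subset S^1\times S^2$ be Mazur's knot. It crosses a sphere $\{*\}\times S^2$ three times, with signs $+,+,-$, and its meridian is essential in its complement. Let $D$ be a disk in this sphere containing exactly two of the points, of opposite sign. The complementary disk meets $K$ once, so $c=\partial D$ is a meridian of $K$ and bounds no disk in the complement.

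Now $q$ full twists along $D$ are realized by rotating the spheres of a collar through angles from $0$ to $2\pi q$, about an axis through the center of $D$ and the third point. For even $q$ this homeomorphism is isotopic to the identity, since $\pi_1SO(3)=\Z/2$. So $K$ has cosmetic generalized crossing changes of every even order.
\end{ex}

\subsection{Questions}

The size of the constant $74$ comes from the hyperbolic case, where the level curve must stay inside the region of Theorem \ref{hkthm}. Our argument gives no information when both slopes are short. A positive answer to the first question below would imply Conjecture \ref{ccc}.

\begin{ques}
Does every cosmetic two-strand twist on a knot in $S^3$ have order $1$ or $5$?
\end{ques}

\begin{ques}
Does Theorem \ref{core} hold for all pairs of distinct slopes, twist-related or not?
\end{ques}

\end{document}
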